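\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,booktabs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Lattice extensions of Kleinian groups and totally geodesic surfaces}
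\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Circle packing shows that a small deformation of a convex cocompact Kleinian group is contained in a lattice. Since lattices have algebraic traces, the deformation usually cannot be avoided. We show that it can be avoided for every torsion-free geometrically finite group with entries in an imaginary quadratic field, and more generally for every such group in the commensurator of an arithmetic lattice of simplest type. This determines which surfaces are totally geodesic in quasi-arithmetic 3--manifolds. We also embed every cusped surface with rational holonomy in hyperbolic manifolds of each dimension, keeping its horoball packing, and obtain reducible Dehn fillings with exactly prescribed slope lengths.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Brooks \cite{brooks}, every convex cocompact Kleinian group has arbitrarily small deformations that are subgroups of cocompact lattices. The proof packs circles into the conformal boundary and moves the group until the packing closes up. Fujii and Soma \cite{fujii-soma} showed in this way that totally geodesic boundaries of hyperbolic 3--manifolds are dense in moduli space. Hoffman and Purcell \cite{HP} proved a version for cusped surfaces, and used it to turn the search for long reducible slopes into a packing problem on planar surfaces.

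None of these theorems places a \emph{given} group in a lattice. Traces in a lattice are algebraic, so only countably many groups can occur, and one would like to know which. Subgroups of arithmetic lattices occur, and Kolpakov, Reid and Slavich \cite{KRS} proved strong embedding theorems for them. Further examples come from cutting arithmetic manifolds along totally geodesic hypersurfaces and regluing, as in the constructions of Gromov and Piatetski-Shapiro \cite{GPS}, Agol \cite{agol}, Belolipetsky and Thomson \cite{BT}, and Bergeron, Haglund and Wise \cite{BHW}; see also \cite{DH,KRiS}. In those constructions, denominators enter the holonomy only across totally geodesic walls. We know of no earlier result that applies to an arbitrary geometrically finite group over a number field.

Our main theorem is a version of the theorem of Brooks in which the group does not move.

\begin{theorem}\label{thm:main}
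Let $E$ be an imaginary quadratic field, and let $\Gamma<\PGL_2(E)$ be a torsion-free geometrically finite Kleinian group. Then $\Gamma$ is contained in a torsion-free lattice $\Lambda<\PGL_2(E)$, and the convex core of $\HH^3/\Gamma$ embeds in $\HH^3/\Lambda$.
\end{theorem}

There is no hypothesis on the topology of $\HH^3/\Gamma$ or on the denominators of its traces, and cusps are allowed. For example, the theorem applies to every Schottky or quasifuchsian group with entries in $\QQ(i)$. It is a special case of Theorem~\ref{thm:extension}, where $\PGL_2(E)$ is replaced by the commensurator of any arithmetic Kleinian group of simplest type. The proof uses no packing of the conformal boundary. We cut $\HH^3/\Gamma$ along a Haken hierarchy, whose surfaces need not be totally geodesic, and close off each surface with a chain of rational mirrors. The use of mirrors along a hierarchy is modelled on Thurston's proof of hyperbolization \cite{morgan}.

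Following Vinberg \cite{vinberg}, call a lattice \emph{quasi-arithmetic} if it lies in the commensurator of an arithmetic lattice. For this class we obtain a complete answer to the embedding problem for surfaces.

\begin{named}{Theorem~\ref{thm:surfaces}}
An orientable hyperbolic surface of finite area embeds as a totally geodesic surface in a quasi-arithmetic hyperbolic 3--manifold if and only if it is quasi-arithmetic.
\end{named}

Circle packing is not available above dimension three. For cusped surfaces, a second construction works in every dimension and keeps track of cusp neighborhoods.

\begin{named}{Theorem~\ref{thm:higher}}
Let $R$ be a cusped orientable hyperbolic surface of finite area with holonomy in $\PGL_2(\QQ)$, and let $H$ be an embedded neighborhood of its cusps. For every $n\geq 3$ there is an orientable finite volume hyperbolic $n$--manifold $M$ such that:
\begin{enumerate}
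\item $R$ embeds in $M$ as a totally geodesic surface.
\item $H$ is the intersection of $R$ with an embedded cusp neighborhood in $M$.
\item Distinct cusps of $R$ lie in distinct cusps of $M$.
\end{enumerate}
\end{named}

Such surfaces are dense in moduli space. Thus \cite[Theorem~2.1]{HP} holds in every dimension, for an explicit dense set of surfaces and with no error in the lengths.

These results suggest that algebraicity is the only obstruction.

\begin{conjecture}\label{conj:algebraic}
Every torsion-free geometrically finite subgroup of $\PGL_2(\overline{\QQ})$ is contained in a lattice of $\PGL_2(\CC)$.
\end{conjecture}

We do not prove this. It would imply that every number field lies in the trace field of a hyperbolic 3--manifold, a weak form of Neumann's realization conjecture \cite{neumann}. Our methods need an arithmetic lattice over the field in question.

The last section gives the applications to surfaces and to reducible Dehn fillings. It makes the slope lengths of \cite{HP} exact and fixes the trace field, but it does not address how long a reducible slope can be.

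\section{Existence of lattice extensions}

We first describe the groups to which the construction applies.

\begin{define}
Let $k\subset\RR$ be a totally real number field, with ring of integers $\mathcal O$. A quadratic space $V$ over $k$ is \emph{admissible} if it has signature $(n,1)$ and is positive definite under every other embedding of $k$. View $\HH^n$ as a sheet of the hyperboloid in $V\otimes_k\RR$. A hyperplane is \emph{rational} if it is orthogonal to a vector of $V$; we use the same word for the half-spaces, circles and discs that it determines. An ideal point is rational if it is spanned by a null vector of $V$. An isometry is rational if it is a real multiple of a $k$--linear map. We write $G_V$ for the group of orientation-preserving rational isometries.
\end{define}

The isometries preserving an $\mathcal O$--lattice in $V$ form an arithmetic lattice, which is commensurated by $G_V$ and whose parabolic fixed points are the rational ideal points. Reflections in rational hyperplanes are rational. The square of a rational isometry is $k$--linear. Hence, when $n=3$, a parabolic element of $G_V$ has a rational fixed point, and rational circles are dense among the circles that it preserves.

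If $V$ is the space of Hermitian $2\times2$ matrices over an imaginary quadratic field $E$, with the form $-\det$, then $G_V=\PGL_2(E)$. So Theorem~\ref{thm:main} follows from the next result.

\begin{theorem}\label{thm:extension}
Let $V$ be an admissible space of dimension four, and let $\Gamma<G_V$ be torsion-free and geometrically finite. Then there is a torsion-free lattice $\Lambda$ with $\Gamma<\Lambda<G_V$ and the following properties.
\begin{enumerate}
\item The convex core of $\HH^3/\Gamma$ embeds in $\HH^3/\Lambda$.
\item Distinct cusps of $\HH^3/\Gamma$ map to distinct cusps of $\HH^3/\Lambda$.
\item If $V$ is anisotropic, for instance if $k\neq\QQ$, then $\Lambda$ is cocompact.
\end{enumerate}
\end{theorem}

The only arithmetic input is the following lemma, valid in every dimension. The argument goes back to Millson \cite{millson}; compare \cite{BT}. A ray or hyperplane is \emph{vertical} in a horoball if it runs into the center of that horoball.

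\begin{lemma}\label{lem:congruence}
Let $L$ be an $\mathcal O$--lattice in an admissible space, on which the bilinear form is integral. Suppose we are given:
\begin{itemize}
\item finitely many rational hyperplanes $H_i$, any two disjoint or orthogonal;
\item finitely many disjoint closed horoballs $B_j$ with rational centers, such that each $H_i$ meeting $B_j$ is vertical in it;
\item a set $K$, consisting of a compact set $K_0$ outside the interiors of the $B_j$ together with vertical rays in the $B_j$ that start in $K_0$.
\end{itemize}
Then for all large integers $N$, every isometry $\gamma$ that preserves $L$ and is congruent to the identity modulo $N$ satisfies the following.
\begin{enumerate}
\item If $\gamma H_i$ meets $H_j$, then either $\gamma H_i=H_j$ and $i=j$, or both $H_i$ and $\gamma H_i$ are orthogonal to $H_j$.
\item If $\gamma B_i$ meets $B_j$, then $\gamma B_i=B_j$ and $i=j$. If $\gamma H_i$ meets $B_j$, then it is vertical in $B_j$.
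\item If $\gamma H_i$ meets $K$, then $\gamma H_i=H_i$. If $\gamma B_j$ meets $K$, then $\gamma B_j=B_j$. If $\gamma K$ meets $K$, then $\gamma=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x,y\in L$ and a bound $b$. The number $\ip{\gamma x}{y}-\ip{x}{y}$ lies in $N\mathcal O$. Its other conjugates are bounded independently of $\gamma$, by the Cauchy--Schwarz inequality for the definite conjugates of the form. Taking norms, we see that for large $N$,
\begin{equation}\label{eq:gap}
|\ip{\gamma x}{y}|\leq b \quad\Longrightarrow\quad \ip{\gamma x}{y}=\ip{x}{y}.
\end{equation}
Letting $y$ run through a basis, we see also that if $\gamma x$ lies in a prescribed bounded set, then $\gamma x=x$.

Choose normal vectors $v_i\in L$ for the $H_i$ and null vectors $u_j\in L$ for the $B_j$. Write $B_j=\{p:-\ip{p}{u_j}\leq r_j\}$. Then $B_i$ meets $B_j$ exactly when $-\ip{u_i}{u_j}\leq 2r_ir_j$, and $H_i$ meets $B_j$ exactly when $|\ip{v_i}{u_j}|\leq r_j|v_i|$. Two distinct hyperplanes meet exactly when $|\ip{v_i}{v_j}|<|v_i||v_j|$. The same criteria apply to translates.

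If $\gamma H_i$ crosses $H_j$, then \eqref{eq:gap} shows that $H_i$ crosses $H_j$ at the same angle, which must be a right angle. If $\gamma H_i=H_j$, then $\gamma v_i$ is bounded, so equals $v_i$. This proves (1). In the two cases of (2), \eqref{eq:gap} shows that the untranslated objects meet, so the relevant inner product is zero both before and after translation. This proves (2).

If $\gamma H_i$, $\gamma B_j$ or $\gamma K_0$ meets $K_0$, then $\gamma v_i$, $\gamma u_j$ or $\gamma$ itself is bounded, and the conclusion of (3) follows. If $\gamma B_j$ meets a ray of $K$, apply (2). If $\gamma H_i$ meets a ray, then it is vertical, so it contains the initial point of that ray. Finally, suppose that $x$ and $\gamma x$ lie in $K$, and that one of them lies in the interior of $B_j$. Then $\gamma$ preserves $B_j$, and sliding both points down their rays shows that $\gamma K_0$ meets $K_0$.
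\end{proof}

For the rest of this section $V$ has dimension four. We will build $\HH^3/\Lambda$ by reflecting a manifold with corners.

\begin{define}
A \emph{block} is an oriented, complete, finite volume hyperbolic 3--manifold with corners, possibly disconnected. Its charts take values in intersections of pairwise orthogonal rational half-spaces, and its transition maps lie in $G_V$. Its faces are colored with finitely many colors, so that two faces meeting along an edge have different colors. A \emph{cusp neighborhood} in a block is an end that is the usual warped product of a ray with a compact Euclidean surface, possibly with boundary and corners.
\end{define}

The induction will pass to subgroups of $\Gamma$, carrying along the mirrors and cusps of the earlier stages.

\begin{define}
A \emph{configuration} $(\Gamma,\cC,\cD)$ consists of the following.
\begin{enumerate}
\item[(A)] A torsion-free geometrically finite group $\Gamma<G_V$ with nonempty domain of discontinuity $\Omega$.
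\item[(B)] A $\Gamma$--invariant set $\cC$ of rational ideal points, in finitely many orbits, called \emph{marked points}. It contains every parabolic fixed point of $\Gamma$ and no other limit point.
\item[(C)] A $\Gamma$--invariant family $\cD$ of closed rational discs, in finitely many orbits. Each disc lies in $\Omega\setminus\cC$, except that it may have one marked point on its boundary. Any two discs are disjoint, or have orthogonal boundaries, or meet only in a marked point. The discs are colored invariantly, and orthogonal discs have different colors.
\end{enumerate}
We write $X$ for the complement in $\HH^3$ of the open half-spaces bounded by the discs of $\cD$.
\end{define}

Place a marked point $\xi$ at infinity in the upper half-space model. Its stabilizer $P_\xi$ is a group of translations of rank at most two. A disc of $\cD$ through $\xi$ is a half-plane. It is $P_\xi$--invariant, since otherwise it would be nested with one of its translates. If the rank is two, let $U_\xi$ be a horoball at $\xi$. Otherwise let $U_\xi$ be the set of points of $\HH^3\cup\CC$ at large Euclidean distance from a fixed point of $\CC$ (rank zero) or from a $P_\xi$--invariant line in $\CC$ (rank one).

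By geometric finiteness \cite{bowditch}, these regions can be chosen invariantly, pairwise disjoint and arbitrarily small, and their complement in $(\HH^3\cup\Omega)\setminus\cC$ is cocompact. After shrinking them, each half-space of $\cD$ meets only the region of its own marked point, if it has one. In particular the half-spaces are locally finite, and $X/\Gamma$ is a manifold with right-angled corners and colored faces.

\begin{define}\label{def:fits}
A closed set $K\subset X/\Gamma$ is \emph{tame} if, for some invariant family of disjoint horoballs centered at the marked points, it consists of a compact set outside their interiors together with vertical rays starting in that set. It \emph{fits} in a block $Q$ if the following hold.
\begin{enumerate}
\item A neighborhood of $K$ in $X/\Gamma$ is isometric to an open subset of $Q$, by a map that preserves colors and is given in charts by elements of $G_V$.
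\item For a sufficiently small family of horoballs, there are disjoint cusp neighborhoods in $Q$ that meet $K$ exactly in its rays. Depth in the horoballs agrees with depth in these neighborhoods, and each neighborhood receives rays from only one orbit of marked points.
\end{enumerate}
\end{define}

Condition (2) is preserved when the horoballs are shrunk, each orbit by its own amount. Every tame set has a tame neighborhood.

The next lemma replaces circle packing. We need to cover only a curve, and this leaves enough freedom to use rational circles.

\begin{lemma}\label{lem:chain}
Let $(\Gamma,\cC,\cD)$ be a configuration. Let $\Sigma$ be the quotient by $\Gamma$ of the part of $\Omega\setminus\cC$ outside the interiors of the discs. Let $c\subset\Sigma$ be a compact, properly embedded, smooth 1--manifold, which misses the corners and meets $\partial\Sigma$ orthogonally. Then we may add arbitrarily small discs to $\cD$, so that the result is a configuration and the interiors of the new discs cover $c$.
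\end{lemma}

\begin{proof}
Consider first a model in $\CC$. Place a disc of radius $2/5$, called a \emph{bead}, at each half-integer. Place a disc of radius $3/10$, called a \emph{link}, at each integer. Since $(2/5)^2+(3/10)^2=(1/2)^2$, consecutive discs are orthogonal. All other pairs are disjoint, and the interiors cover the real axis. The imaginary axis is orthogonal to the link at $0$ and misses all the other discs.

Now fix a smooth conformal metric on $(\Omega\setminus\cC)/\Gamma$, and divide each component of $c$ into arcs of a common small length $\delta$. At the midpoint of each arc place a rational bead, with center and radius within $o(\delta)$ of those prescribed by the model at scale $\delta$. Each division point then has two neighbors: either two beads, or a bead and a circle of $\partial\Sigma$. After rescaling by $1/\delta$, these converge to their counterparts in the model, uniformly as $\delta\to0$.

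The circles orthogonal to both neighbors correspond to the vectors in a two-dimensional subspace defined over $k$. This subspace varies continuously with the neighbors, and rational vectors are dense in it. Hence at each division point there is a rational link, exactly orthogonal to both neighbors and within $o(\delta)$ of the model. Disjointness and covering are open conditions, so they hold for small $\delta$. Lift the new discs to $\Omega$, and use one new color for beads and another for links.
\end{proof}

\begin{prop}\label{prop:fit}
In any configuration, every tame set fits in a block.
\end{prop}

\begin{proof}
Say that the trivial group has \emph{height} zero. Say that a group has height at most $j+1$ if it acts on a tree, without inversions and with finite quotient, so that the vertex stabilizers are finitely generated and have height at most $j$. The group $\Gamma$ is the fundamental group of a compact, orientable, irreducible 3--manifold with nonempty boundary. Such a manifold has a Haken hierarchy \cite[Chapter~13]{hempel}, so $\Gamma$ has finite height. We induct on the height. Let $K$ be a tame set.

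Suppose first that $\Gamma$ is trivial, so that $\cC$ and $\cD$ are finite. Apply Lemma~\ref{lem:congruence} to the planes of $\cD$, to small horoballs at the marked points, and to a tame neighborhood of $K$ in $\HH^3$. We obtain a torsion-free, orientation-preserving congruence group $\Lambda_0$. In the finite volume manifold $\HH^3/\Lambda_0$, the planes project to embedded surfaces. Two of these surfaces meet only at right angles, and only if their colors differ. The neighborhood of $K$ embeds, and meets the surfaces only where it met the original planes. The horoballs project to neighborhoods of distinct cusps, in which the surfaces are vertical. Cutting $\HH^3/\Lambda_0$ along the surfaces gives a block in which $K$ fits.

Now let $\Gamma$ act on a tree $T$ with vertex stabilizers of smaller height. There are four steps.

\smallskip
\textbf{Step 1: Enclose the marked points.}
Place a marked point $\xi$ at infinity. If $P_\xi$ has rank one, then $\cD$ contains at most two half-planes, both parallel to the direction of translation. Add such half-planes until there are two, bounding a strip. If $P_\xi$ is trivial, then the half-planes of $\cD$ lie along some of the sides of a rectangle. Add half-planes along the missing sides.

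The new half-planes can be chosen rational and arbitrarily far out. So we may assume that their half-spaces lie in $U_\xi$ and miss $K$. They then miss all discs that do not pass through $\xi$. Do this invariantly, with two new colors for the two directions. We again have a configuration, and we keep the notation $\cD$ and $X$.

Let $\widehat X$ be the closure of $X$ in $(\HH^3\cup\Omega)\setminus\cC$. Now $\widehat X/\Gamma$ consists of a compact manifold with corners together with finitely many cusp neighborhoods. In particular, its ideal boundary $\Sigma$ is compact.

\smallskip
\textbf{Step 2: Close off the splitting surface.}
Since $\Gamma$ acts freely and properly on $\widehat X$, there is an equivariant map $\phi\colon\widehat X\to T$. Choose it to be constant on vertical rays in the cusp neighborhoods and transverse to the midpoints of the edges. The preimage of the midpoints projects to a two-sided surface in $\widehat X/\Gamma$. After an isotopy, its intersection $c$ with $\Sigma$ satisfies the hypotheses of Lemma~\ref{lem:chain}.

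Cover $c$ with new discs, so small that their half-spaces miss $K$ and the cusp neighborhoods. Let $\cD'$ be the enlarged family and $X'\subset X$ the corresponding region. Let $F$ be the part of the surface in $X'/\Gamma$, made transverse to the new faces by a small perturbation. The new half-spaces contain a neighborhood of $c$, so $F$ is tame. It is properly embedded, with its boundary on the colored faces.

\smallskip
\textbf{Step 3: Fit the pieces.}
Give the edges of $T$ length one, and let $K^+$ be a tame neighborhood of $K\cup F$ in $X'/\Gamma$. Let $v$ be a vertex of $T$, with stabilizer $A$. Let $\widetilde K_v$ be the set of points lying over $K^+$ that $\phi$ sends within distance $3/4$ of $v$, and put $K_v=\widetilde K_v/A$. A compact subset of $\widehat X$ has image in finitely many edges of $T$. It follows that $K_v$ consists of a compact set together with vertical rays in finitely many $A$--orbits of horoballs.

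Let $\cD_v$ consist of the discs of $\cD'$ whose closed half-spaces meet $\widetilde K_v$. By local finiteness these lie in finitely many $A$--orbits. Let $\cC_v\subset\cC$ consist of the parabolic fixed points of $A$, the endpoints of the rays of $\widetilde K_v$, and the marked points on discs of $\cD_v$.

We claim that $(A,\cC_v,\cD_v)$ is a configuration. By a theorem of Thurston, a finitely generated subgroup of a geometrically finite group with nonempty domain of discontinuity is geometrically finite \cite[Proposition~7.1]{morgan}. This gives (A). A point of $\cC$ is not a conical limit point of $\Gamma$, hence not of $A$. So if it is a limit point of $A$, it is a parabolic fixed point of $A$. This gives (B), and (C) is inherited from $\cD'$.

The region determined by $\cD_v$ agrees with $X'$ near $\widetilde K_v$, and $K_v$ is tame in the new configuration. By induction, $K_v$ fits in a block $Q_v$. Choose one such block for each vertex of $T/\Gamma$. After shrinking, we may assume that the horoballs used for all the $Q_v$ come from a single $\Gamma$--invariant family.

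\smallskip
\textbf{Step 4: Cut and exchange.}
For each edge $e$ of $T/\Gamma$, let $F_e$ be the part of $F$ lying over its midpoint. The disjoint union of the $Q_v$ contains two copies of $F_e$, one for each end of $e$. All these copies are disjoint and properly embedded, and each has a neighborhood identified with a neighborhood of $F_e$ in $X'/\Gamma$. Each copy has a \emph{near} side, facing the vertex whose block contains it, and a \emph{far} side.

Cut along all the copies. For each $e$, glue the two near sides to each other and the two far sides to each other, by the identity of $F_e$. The two near sides are the two sides of $F_e$ in $X'/\Gamma$, and so are the two far sides. Hence the result $Q$ is locally isometric to $X'/\Gamma$ along each seam. It is an oriented hyperbolic manifold with right-angled corners, with transition maps in $G_V$ and properly colored faces, and its volume is finite.

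Outside the chosen cusp neighborhoods we have cut only along compact surfaces. Inside them, the surfaces are vertical and the gluing preserves depth. So the cusp neighborhoods are reassembled into cusp neighborhoods, and $Q$ is complete. Thus $Q$ is a block.

Gluing the near sides reassembles the interior of $K^+$, which is a neighborhood of $K$. Each cusp neighborhood of $Q$ is made from pieces that belong to a single $\Gamma$--orbit of marked points. Therefore $K$ fits in $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
If $\Gamma$ is a lattice, take $\Lambda=\Gamma$. Otherwise, form a configuration by letting $\cC$ be the set of parabolic fixed points and letting $\cD$ be empty. Choose a connected tame set $K$ that contains the convex core, carries the fundamental group and enters every cusp. By Proposition~\ref{prop:fit}, it fits in a block $Q$.

Suppose that $Q$ has $m$ colors. In $Q\times(\ZZ/2)^m$, identify $(x,a)$ with $(x,a+e_i)$ whenever $x$ lies in a face of color $i$. Faces meet at right angles, and those that meet have different colors. So the result is a complete orientable hyperbolic manifold of finite volume, without boundary. Let $M$ be the component containing $K\times\{0\}$.

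The charts of $M$ differ by rational isometries, so its holonomy group $\Lambda$ is a torsion-free lattice in $G_V$. Choose the developing map to extend the inclusion of the preimage of $K$ in $\HH^3$. Then $\Gamma<\Lambda$, and (1) holds. Property (2) follows from Definition~\ref{def:fits}(2). If $V$ is anisotropic, then $G_V$ has no parabolic elements, which gives (3).
\end{proof}

\section{Cusped surfaces in higher dimensions}

Chains of orthogonal circles are special to dimension three. For a cusped surface, however, we can cut along ideal geodesics and use totally geodesic walls. The difficulty is then to make the walls on the two sides isometric, rather than merely commensurable. We do this by attaching a canonical arithmetic manifold to each ideal triangle, in the spirit of the hyperbolization of Charney and Davis \cite{CD}.

\begin{theorem}\label{thm:higher}
Let $R$ be a cusped orientable hyperbolic surface of finite area with holonomy in $\PGL_2(\QQ)$, and let $H$ be an embedded neighborhood of its cusps. For every $n\geq 3$ there is an orientable finite volume hyperbolic $n$--manifold $M$ such that:
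\begin{enumerate}
\item $R$ embeds in $M$ as a totally geodesic surface.
\item $H$ is the intersection of $R$ with an embedded cusp neighborhood in $M$.
\item Distinct cusps of $R$ lie in distinct cusps of $M$.
\end{enumerate}
\end{theorem}

Here cusp neighborhoods are open, so their boundaries are allowed to touch.

\subsection{The triangulation}
Write $R=\HH^2/\Gamma$. Let $V_0$ be the space of symmetric rational $2\times2$ matrices with the form $-\det$. The group $\Gamma$ acts on it by the $\QQ$--linear isometries $S\mapsto gSg^{T}/\det g$. Let $V=V_0\oplus\QQ^{n-2}$, with a sum of squares on the second summand and with $\Gamma$ acting trivially there. This places $\HH^2$ in $\HH^n$.

Triangulate $R$ by refining the Epstein--Penner decomposition \cite{EP} associated with $H$, and lift the triangulation to $\HH^2$.

\begin{lemma}\label{lem:opposite}
In each triangle, the horoball of $H$ at a vertex is disjoint from the opposite side.
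\end{lemma}

\begin{proof}
Let $a,b,c$ be the lambda lengths \cite{penner} of the sides. These are at least $1$, because $H$ is embedded. The faces of the Epstein--Penner convex hull are Euclidean, so $a<b+c$. The horocyclic arc at the vertex opposite $a$ has length $a/(bc)<1/b+1/c\leq2$. Its horoball reaches the opposite side only if this length is at least $2$.
\end{proof}

The parabolic fixed points of $\Gamma$ are rational. Choose a future-pointing null vector in $V_0$ for each of them, $\Gamma$--invariantly. After multiplying by a common integer, we may assume that the vectors at the vertices of any triangle have integral inner products.

\subsection{The arithmetic pieces}
For a triangle $\tau$ with vertex vectors $u_1,u_2,u_3$, and for its side $e$ with vertex vectors $u_1,u_2$, put
\[
L_\tau=\ZZ u_1\oplus\ZZ u_2\oplus\ZZ u_3\oplus\ZZ^{n-2},\qquad
L_e=\ZZ u_1\oplus\ZZ u_2\oplus\ZZ^{n-2}.
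\]
The lattice $L_e$ spans a hyperplane $H_e$, which meets $\HH^2$ orthogonally along $e$. Note that $L_e$ depends only on $e$, and is a direct summand of $L_\tau$ for both adjacent triangles.

Identify $V\otimes V$ with $\mathrm{End}(V)$ by sending $a\otimes b$ to the map $x\mapsto\ip{x}{a}b$. For $L=L_\tau$ or $L_e$, the subgroup $L\otimes L$ is closed under composition and under adjoints. Hence, for an integer $N\geq3$,
\[
\Lambda(L)=\{\gamma\in\mathrm{Isom}(\HH^n):\ \gamma-1\in N(L\otimes L)\}
\]
is a group. The group $\Lambda(L_\tau)$ lies in the principal congruence subgroup of level $N$ for $L_\tau$, and contains one of higher level. So it is a torsion-free, orientation-preserving lattice. Put $M_\tau=\HH^n/\Lambda(L_\tau)$.

\begin{lemma}\label{lem:match}
If $e$ is a side of $\tau$, then the stabilizer of $H_e$ in $\Lambda(L_\tau)$ is $\Lambda(L_e)$.
\end{lemma}

\begin{proof}
Let $v\in L_\tau$ be a primitive normal vector to $H_e$. An element $\gamma$ of the stabilizer sends $v$ to $\pm v$, and the congruence condition forces $\gamma v=v$. So both $\gamma-1$ and its adjoint kill $v$. This says that $\gamma-1\in v^\perp\otimes v^\perp$. Since $L_e=L_\tau\cap v^\perp$ is a direct summand,
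\[
(L_\tau\otimes L_\tau)\cap(v^\perp\otimes v^\perp)=L_e\otimes L_e .
\]
Thus $\gamma\in\Lambda(L_e)$. Conversely, every element of $\Lambda(L_e)$ lies in $\Lambda(L_\tau)$ and fixes $v$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:higher}}
There are finitely many $\Gamma$--orbits of triangles, so we may take $N$ large for all of them at once. Apply Lemma~\ref{lem:congruence} to the three disjoint hyperplanes $H_e$ of a triangle $\tau$, with $K=\tau$. Together with Lemma~\ref{lem:match}, it shows that $M_\tau$ contains three disjoint, embedded, two-sided walls $H_e/\Lambda(L_e)$. It also contains an embedded copy of $\tau$, which meets the walls only in its sides.

Take one manifold $M_\tau$ for each triangle of $R$. For each edge $e$ of $R$, the wall $H_e/\Lambda(L_e)$ appears twice. Cut along both copies, glue together the two sides that face the triangles, and glue together the two remaining sides. This gives an oriented hyperbolic manifold of finite volume, in which the triangles reassemble to form $R$. Let $M$ be the component containing $R$.

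We check that $M$ is complete. For each primitive future-pointing null vector $u\in L_\tau$, consider the horoball $\{p:-\ip{p}{u}\leq\epsilon\}$. Inner products in $L_\tau$ are integers. So for small $\epsilon$ these horoballs are disjoint, and they meet only those lifts of walls that are vertical in them. Their complement is compact in $M_\tau$. The ones meeting $H_e$ correspond to the primitive null vectors of $L_e$, so they agree on the two sides of the gluing. Hence $M$ is the union of a compact set and finitely many complete cusps. This proves (1).

Next write the horoball of $H$ at the vertex $u_i$ of $\tau$ as $\{p:-\ip{p}{u_i}<r_i\}$. For every primitive future-pointing null vector $u\in L_\tau$ with $u\equiv u_i$ modulo $NL_\tau$, take the horoball $\{p:-\ip{p}{u}<r_i\}$ in $\HH^n$. Label it by the cusp of $R$ at $u_i$. This family is invariant under $\Lambda(L_\tau)$.

Inner products of these vectors with each other, and with the normals to lifts of walls, are congruent modulo $N$ to the corresponding inner products in the original triangle. So they are either equal to those or large. The horoballs of $H$ are disjoint, and by Lemma~\ref{lem:opposite} they miss the opposite sides. It follows, as in Lemma~\ref{lem:congruence}, that the horoballs in our family are disjoint and meet only vertical walls. Similarly, only the three original horoballs meet $\tau$.

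Suppose that one of these vectors $u$ lies in $L_e$, where $e$ has vertices $u_1,u_2$. Then $i\in\{1,2\}$ and $u\equiv u_i$ modulo $NL_e$. This condition depends only on $e$. So the horoballs and their labels match across the gluing, and they descend to an embedded cusp neighborhood in $M$ that meets $R$ in $H$. Each component carries a single label. This proves (2) and (3). \qed

\section{Surfaces and reducible fillings}

We now apply the two constructions, first to surfaces and then to Dehn filling.

\subsection{Quasi-arithmetic surfaces}

\begin{theorem}\label{thm:surfaces}
An orientable hyperbolic surface of finite area embeds as a totally geodesic surface in a quasi-arithmetic hyperbolic 3--manifold if and only if it is quasi-arithmetic.
\end{theorem}

\begin{proof}
Belolipetsky, Bogachev, Kolpakov and Slavich \cite{BBKS} proved that a finite volume totally geodesic submanifold, of dimension at least two, in a quasi-arithmetic hyperbolic manifold is quasi-arithmetic. This gives one direction.

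Conversely, let $R=\HH^2/\Gamma$ be quasi-arithmetic. Then $\Gamma$ lies in the projective unit group of a quaternion algebra over a totally real field $k$, ramified at all real places but the given one \cite[Chapter~8]{MR}. It acts by conjugation on the space $V_0$ of pure quaternions, preserving the norm form. After scaling by an element of $k$ with suitable signs, this form is admissible of signature $(2,1)$. Let $V=V_0\oplus k$, with the form $x^2$ on the second summand. Then $\Gamma<G_V$ is geometrically finite with convex core $R$, and Theorem~\ref{thm:extension} applies.
\end{proof}

In the density theorems of \cite{brooks,fujii-soma,HP}, the field of definition depends on the circle packing. Theorem~\ref{thm:main} allows us to fix it beforehand.

\begin{corollary}\label{cor:dense}
Fix an imaginary quadratic field $E$. The groups contained in lattices of $\PGL_2(E)$ are dense in Schottky space of each rank, and in the Teichm\"uller space of each orientable surface of finite type. For each $n\geq3$, the cusped surfaces that embed as totally geodesic surfaces in finite volume hyperbolic $n$--manifolds are dense in moduli space.
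\end{corollary}

\begin{proof}
Being a Schottky group is an open condition on the generators, and $\PGL_2(E)$ is dense in $\PGL_2(\CC)$. Closed surfaces with holonomy in $\PGL_2(\QQ)$ are dense by a theorem of Takeuchi \cite{takeuchi}. For cusped surfaces, take rational lambda lengths in Penner's coordinates \cite{penner}. The cross-ratios of adjacent triangles are then rational, so the holonomy is conjugate into $\PGL_2(\QQ)$. Now apply Theorems~\ref{thm:main} and~\ref{thm:higher}.
\end{proof}

\subsection{Reducible fillings}

For planar surfaces we obtain an exact form of \cite[Theorem~2.6]{HP}.

\begin{corollary}\label{cor:reducible}
Let $R$ be a punctured sphere with holonomy in $\PGL_2(\QQ)$, and let $H$ be an embedded cusp neighborhood with boundary lengths $\ell_1,\dots,\ell_m$. Then there is a hyperbolic 3--manifold $M$ with invariant trace field $\QQ(i)$, and there are slopes $s_1,\dots,s_m$ on distinct cusps of $M$, such that:
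\begin{enumerate}
\item On an embedded cusp neighborhood, $s_j$ has length exactly $\ell_j$.
\item The filled manifold $M(s_1,\dots,s_m)$ is reducible.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $M$ from Theorem~\ref{thm:higher} with $n=3$. In this case $V$ is the space of Hermitian matrices over $\QQ(i)$, so the holonomy of $M$ lies in $\PGL_2(\QQ(i))$. Its invariant trace field is a non-real subfield of $\QQ(i)$, hence equals $\QQ(i)$.

Since $R$ is totally geodesic, it meets each cusp torus in a Euclidean geodesic. This gives a slope $s_j$ of length $\ell_j$. After filling, $R$ closes up to a sphere that meets each core curve once. This sphere is nonseparating, so the filling is reducible.
\end{proof}

Any horoball packing of a planar surface can be shrunk slightly and then approximated by one on a rational surface. So every lower bound on reducible slope lengths that comes from a packing, including the bound $10/\sqrt3$ of \cite{HP}, is approached by manifolds with invariant trace field $\QQ(i)$.

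\subsection{Remaining cases}

Table~\ref{tab:summary} compares the earlier density theorems with the exact results proved here.

\begin{table}[h]
\begin{tabular}{lccl}
Object & Dimension & After deformation & Without deformation\\
\midrule
Convex cocompact group & $3$ & \cite{brooks} & if contained in $G_V$\\
Closed surface & $3$ & \cite{fujii-soma} & if quasi-arithmetic\\
Cusped surface & $3$ & \cite{HP} & if quasi-arithmetic\\
Cusped surface & $n\geq4$ & Corollary~\ref{cor:dense} & if defined over $\QQ$\\
\end{tabular}
\medskip
\caption{Embeddings in finite volume hyperbolic manifolds of the given dimension.}
\label{tab:summary}
\end{table}

Two restrictions remain even within arithmetic commensurators. Lemma~\ref{lem:chain} needs a dense set of rational planes, and it needs the boundary of a splitting surface to be one-dimensional. This leaves the following questions.

\begin{question}
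Does Theorem~\ref{thm:extension} hold in the commensurator of an arithmetic Kleinian group that contains no totally geodesic surfaces?
\end{question}

\begin{question}
If $V$ is admissible of signature $(n,1)$ with $n\geq4$, is every convex cocompact subgroup of $G_V$ contained in a lattice?
\end{question}

\end{document}
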